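\documentclass[reqno,11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{parskip}
\usepackage{hyperref}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\psaw}{\mathsf{W}}
\newcommand{\saw}{\mathrm{SAW}}
\newcommand{\sap}{\mathrm{SAP}}
\newcommand{\closes}{\text{ closes}}
\newcommand{\flip}{\mathbin{\triangle}}

\title[The closing probability via entropy]{On self-avoiding polygons and walks: \\ the closing probability via entropy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $d \geq 2$. Hammond proved that a uniform self-avoiding walk of length $n$ in $\Z^d$ ends next to its starting point with probability at most $n^{-1/2+o(1)}$. We give a short proof of this theorem, with the sharper bound $C (\log n)^{1/2} n^{-1/2}$. In place of the snake method, we use one inequality between polygon and walk numbers, which follows from the chain rule for entropy. The only result on self-avoiding walk that we quote is Kesten's pattern theorem. The same inequality shows that the probability is at most $n^{-1+\eps}$ on a set of lengths of density one, for each $\eps > 0$.
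\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Self-avoiding walk is the standard lattice model of a linear polymer, and the monograph~\cite{MS93} gives an account of its classical theory. A long walk ought to be unlikely to finish beside the point where it began. This is awkward to prove, in part because the uniform laws on walks of different lengths are not the marginals of a single process. Here we compare different lengths by means of entropy.

\subsection{The model and the main result}

Fix $d \geq 2$. By a {\em walk} of length $n$ we mean a sequence $\gamma = (\gamma_0,\ldots,\gamma_n)$ of distinct points of $\Z^d$ in which consecutive points are nearest neighbours. Those with $\gamma_0 = 0$ form the set $\saw_n$, whose cardinality is $c_n$. We write $\Gamma$ for a sample of the uniform law $\psaw_n$ on this set. A walk of length $n \geq 2$ {\em closes} if $\gamma_n$ is a neighbour of $\gamma_0$. This forces $n$ to be odd.

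\begin{definition}
A polygon of length $m$ is the edge set of a cycle with $m$ edges in the nearest-neighbour graph on $\Z^d$. We write $\sap_m$ for the set of translation classes of such polygons, and $p_m$ for the number of classes. Thus $p_m > 0$ exactly when $m$ is even and at least four.
\end{definition}

A closing walk is a polygon together with a starting vertex and a direction of travel. Hence the {\em closing probability} is given by
\begin{equation}\label{e.closing}
\psaw_n \big( \Gamma \closes \big) = \frac{2(n+1)\, p_{n+1}}{c_n} \, .
\end{equation}

\begin{theorem}\label{t.main}
Let $d \geq 2$. There is a constant $C = C(d)$ such that, for every odd $n \geq 3$,
$$
\psaw_n \big( \Gamma \closes \big) \leq C \Big( \frac{\log n}{n} \Big)^{1/2} \, .
$$
In particular, given $\eps > 0$, the closing probability is at most $n^{-1/2+\eps}$ for all sufficiently large odd $n$.
\end{theorem}

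The second assertion is the main theorem of Hammond's paper~\cite{HamPattern}. It improved on the bound $n^{-1/4+\eps}$ of Duminil-Copin, Glazman, Hammond and Manolescu~\cite{DGHM}. Both papers argue by contradiction, through what~\cite{HamPattern} calls the snake method. Our purpose is to give a simpler, direct proof.

\subsection{A stronger bound for typical lengths}

Polygon joining gives further bounds in the plane, though not at every length. When $d=2$, Hammond obtained $n^{-1/2+\eps}$ in this way on a set of odd $n$ of density one~\cite{HamJoin}. Adding the snake method, he reached $n^{-4/7+\eps}$ on a set of positive upper density~\cite{HamPolygon}. A by-product of our argument strengthens both bounds and holds in every dimension.

\begin{theorem}\label{t.typical}
Let $d \geq 2$. There is a constant $C = C(d)$ such that, for every integer $N \geq 2$,
$$
\sum_{n=N}^{2N} \psaw_n \big( \Gamma \closes \big) \leq C \log N \, .
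$$
In particular, given $\eps > 0$, the closing probability is at most $n^{-1+\eps}$ for all $n$ outside a set of density zero.
\end{theorem}

\subsection{Predictions, and results in high dimensions}

Neither theorem is expected to be sharp. The predicted decay for $d=2$ is $n^{-59/32+o(1)}$, and for $d \geq 5$ the lace expansion analysis of Hara and Slade~\cite{HS92} gives better bounds than ours. The introduction of~\cite{HamPattern} discusses both points.

\subsection{The method and its relation to earlier work}

Put $\lambda = c_n^{1/n}$. The first of our two steps is the inequality
\begin{equation}\label{e.intro}
\sum_{m > n} 2m \, p_m \, \lambda^{-m} \leq 1 \, .
\end{equation}
By~(\ref{e.closing}), its first term is the closing probability divided by $\lambda$. The second step shows that, up to a negligible error, an order of $(n/\log n)^{1/2}$ further terms are each at least a constant multiple of the first. Theorem~\ref{t.main} follows.

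Three ideas are inherited from~\cite{DGHM,HamPattern}: a polygon may be rooted at any of its vertices; closing at one time competes with closing at another; and local patterns allow length to be varied by about $n^{1/2}$. The inequality~(\ref{e.intro}), which we have not found in the literature, expresses the first two. It resembles Kraft's inequality for prefix codes, and its proof adapts the standard argument that conditional entropies decrease along a stationary sequence; see~\cite[Sections~5.2 and~4.2]{CT}.

The second step is a variant of the double counting behind Kesten's ratio limit theorem~\cite{Kesten}, for which see also~\cite[Section~7.3]{MS93} and~\cite[Section~3.1]{DGHM}. We carry it out with the length-changing moves of the BFACF algorithm. The numbers of such moves are the positive and negative atmospheres that Janse van Rensburg and Rechnitzer~\cite{JvRR} related to $p_{m+2}/p_m$.

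Much of the apparatus of~\cite{HamPattern} is thereby avoided. We need no conditional closing probabilities, no bootstrap over avoidance events, no reflected walks, no shells or resampling, and no local limit theorem. The Hammersley--Welsh bound and the lower bound on $p_m$ are not used either.

\subsection{Structure of the paper}

Section~\ref{s.prelim} collects the classical facts that we need. Section~\ref{s.entropy} proves~(\ref{e.intro}) and deduces Theorem~\ref{t.typical}. Section~\ref{s.flips} contains the second step and the proof of Theorem~\ref{t.main}, which does not depend on Subsection~\ref{s.typical}.

\section{Some preliminaries}\label{s.prelim}

\subsection{Notation}

The standard basis of $\Z^d$ is $e_1,\ldots,e_d$, and logarithms are natural. Constants, including the threshold implicit in the phrase `sufficiently large', depend only on $d$ unless another parameter is named.

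\subsection{Entropy}

A random variable $X$ with finitely many values has entropy $H(X) = - \sum_x \PP(X=x) \log \PP(X=x)$. The conditional entropy $H(X \mid Y)$ is the entropy of the law of $X$ given $Y=y$, averaged over $y$. We use three textbook facts~\cite[Chapter~2]{CT}.
\begin{itemize}
\item If $X$ takes at most $k$ values, then $H(X) \leq \log k$.
\item The chain rule: $H(X_1,\ldots,X_k) = \sum_{i=1}^k H(X_i \mid X_1,\ldots,X_{i-1})$.
\item Conditioning reduces entropy: $H(X \mid Y,Y') \leq H(X \mid Y)$.
\end{itemize}

\subsection{Classical counting results}

Cutting a walk in two shows that $c_{m+n} \leq c_m c_n$. Hence $c_n^{1/n}$ converges to its infimum, the connective constant $\mu$. Since $2^n \leq c_n \leq (2d)^n$, we have
\begin{equation}\label{e.mu}
2 \leq \mu \leq c_n^{1/n} \leq 2d \qquad \text{for all $n \geq 1$} \, .
\end{equation}
The next bound is classical (compare~\cite[Section~3.2]{MS93}), and we include its short proof.

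\begin{lemma}\label{l.polygon}
For every $m$, we have $p_m \leq \mu^m$.
\end{lemma}

\noindent{\bf Proof.}
Call a walk {\em rising} if its first vertex is its least and its last vertex is its greatest in the lexicographic order. This order is translation invariant, so rising walks placed end to end form a rising walk. The number $\beta_m$ of rising elements of $\saw_m$ thus satisfies $\beta_m^k \leq c_{km}$ for all $k$, whence $\beta_m \leq \mu^m$.

Translate a polygon of length $m$ so that its least vertex is $0$, and let $v$ be its greatest. The polygon consists of two rising walks from $0$ to $v$. Placed end to end, in an order chosen arbitrarily, they form a rising walk of length $m$ from $0$ to $2v$. This walk determines $v$, and so determines the two pieces. Hence $p_m \leq \beta_m$. \qed

\medskip

An {\em occurrence} of a walk $\chi$ of length $\ell \geq 1$ in a walk $\gamma$ is an index $i$ for which $(\gamma_i,\ldots,\gamma_{i+\ell})$ is a translate of $\chi$. Here is Kesten's pattern theorem~\cite[Theorem~1]{Kesten}, in the form given in~\cite[Theorem~7.2.3]{MS93}.

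\begin{theorem}[Kesten]\label{t.kesten}
Suppose that there are walks with arbitrarily many occurrences of $\chi$. Then there exists $\kappa > 0$ such that
$$
\limsup_{n \to \infty} \Big( \# \big\{ \gamma \in \saw_n : \text{$\chi$ has at most $\kappa n$ occurrences in $\gamma$} \big\} \Big)^{1/n} < \mu \, .
$$
\end{theorem}

\section{The entropy method: a general inequality}\label{s.entropy}

The result of this section uses the walk number at one length to control the polygon numbers at all greater lengths.

\begin{theorem}\label{t.kraft}
For every $n \geq 1$,
$$
\sum_{m > n} 2m \, p_m \, c_n^{-m/n} \leq 1 \, .
$$
\end{theorem}

\subsection{Revealing a polygon one step at a time}

A {\em loop} of length $m \geq 4$ is a word $(x_1,\ldots,x_m)$ in the letters $\pm e_1,\ldots,\pm e_d$ whose partial sums $x_1 + \cdots + x_i$, $1 \leq i \leq m$, are distinct, the last of them being zero. It lists the steps in a tour of a polygon from a chosen vertex in a chosen direction. There are therefore $2m p_m$ loops of length $m$, and every cyclic shift of a loop is a loop.

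We will reveal a random loop letter by letter. The letters cost at most $\frac1n \log c_n$ in entropy on average. The length of the loop costs nothing extra, because it can be read off from the first return to the origin.

\medskip

\noindent{\bf Proof of Theorem~\ref{t.kraft}.}
Set $\lambda = c_n^{1/n}$. Fix an even $M > \max\{n,3\}$ and write
$$
Z = \sum_{n < m \leq M} 2m \, p_m \, \lambda^{-m} \, .
$$
It is enough to show that $Z \leq 1$. Let $X = (X_1,\ldots,X_L)$ be the random loop that equals any given loop of length $m \in (n,M]$ with probability $\lambda^{-m}/Z$. By the definition of entropy,
\begin{equation}\label{e.exact}
H(X) = \EE [L] \log \lambda + \log Z \, .
\end{equation}
Put $X_i = 0$ for $L < i \leq M$. The padded word carries the same information as $X$, so the chain rule gives
\begin{equation}\label{e.chain}
H(X) = H(X_1,\ldots,X_n) + \sum_{i=n+1}^M H(X_i \mid X_1,\ldots,X_{i-1}) \, .
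\end{equation}
Since $L > n$, the letters $X_1,\ldots,X_n$ are the steps of an element of $\saw_n$. The first term is thus at most $\log c_n = n \log \lambda$.

Now fix $i \in (n,M]$, and write $H_i$ for entropy under the law $\PP( \, \cdot \mid L \geq i)$. The event $\{ L \geq i \}$ is determined by $X_1,\ldots,X_{i-1}$, since it says that none of the first $i-1$ partial sums is zero. Off this event, $X_i = 0$. Therefore
\begin{equation}\label{e.stop}
H(X_i \mid X_1,\ldots,X_{i-1}) = \PP(L \geq i) \, H_i(X_i \mid X_1,\ldots,X_{i-1}) \, .
\end{equation}
Given $L = m$, the word $X$ is uniform among loops of length $m$, and so its law is invariant under cyclic shifts. Let $1 \leq j \leq n$. Averaging over $m \geq i$, we see that $(X_{i-j+1},\ldots,X_i)$ and $(X_1,\ldots,X_j)$ have the same law under $\PP( \, \cdot \mid L \geq i)$. As conditioning reduces entropy,
\begin{align*}
H_i(X_i \mid X_1,\ldots,X_{i-1}) & \leq H_i(X_i \mid X_{i-j+1},\ldots,X_{i-1}) \\
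& = H_i(X_j \mid X_1,\ldots,X_{j-1}) \, .
\end{align*}
Average this over $1 \leq j \leq n$ and apply the chain rule to obtain
\begin{equation}\label{e.step}
H_i(X_i \mid X_1,\ldots,X_{i-1}) \leq \tfrac1n H_i(X_1,\ldots,X_n) \leq \tfrac1n \log c_n = \log \lambda \, .
\end{equation}
Together, (\ref{e.chain}), (\ref{e.stop}) and~(\ref{e.step}) yield
$$
H(X) \leq \Big( n + \sum_{i=n+1}^M \PP(L \geq i) \Big) \log \lambda = \EE[L] \log \lambda \, .
$$
Comparison with~(\ref{e.exact}) shows that $\log Z \leq 0$. \qed

\subsection{The closing probability at typical lengths}\label{s.typical}

Theorem~\ref{t.kraft} bounds the sum of the closing probabilities over any set of comparable lengths on which $c_n^{1/n}$ is nearly constant. An order of $\log N$ such sets will suffice.

\medskip

\noindent{\bf Proof of Theorem~\ref{t.typical}.}
Write $\lambda_n = c_n^{1/n}$. By~(\ref{e.mu}), the integers in $[N,2N]$ are partitioned by the sets
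$$
I_j = \big\{ n \in [N,2N] : j \leq N \log (\lambda_n/\mu) < j+1 \big\} \, , \qquad j = 0,1,2,\ldots
$$
Suppose that $I_j$ is non-empty, with least element $\ell$. Each $n \in I_j$ satisfies $\lambda_\ell \leq e^{1/N} \lambda_n$, and so $\lambda_\ell^{n+1} \leq 2d e^2 c_n$. By~(\ref{e.closing}) and Theorem~\ref{t.kraft},
$$
\sum_{n \in I_j} \psaw_n \big( \Gamma \closes \big) \leq 2d e^2 \sum_{n \geq \ell} 2(n+1) \, p_{n+1} \, \lambda_\ell^{-(n+1)} \leq 2d e^2 \, .
$$
We use this bound for $j < 2 \log N$. Every remaining $n$ has $c_n \geq N^2 \mu^n$, so its closing probability is at most $2(2N+1) \mu N^{-2}$ by Lemma~\ref{l.polygon}. These $n$ contribute at most $8\mu$ in all, and the first assertion follows.

For $\eps \in (0,1)$, we deduce that the closing probability exceeds $n^{-1+\eps}$ for at most $C (2N)^{1-\eps} \log N$ values of $n \in [N,2N]$. Summing over dyadic $N$ gives the second assertion. \qed

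\section{The entropy method applied via plaquette flips}\label{s.flips}

To reach every length, we show that the first term of the series in Theorem~\ref{t.kraft} is either negligible or a small fraction of the whole.

\begin{proposition}\label{p.spread}
There is a constant $C$ such that, for all sufficiently large even $N$ and all $\lambda \geq \mu$,
$$
p_N \lambda^{-N} \leq C \Big( \frac{\log N}{N} \Big)^{1/2} \sum_{m \geq N} p_m \lambda^{-m} \, + \, \frac{2}{N^2} \, .
$$
\end{proposition}

\noindent{\bf Proof of Theorem~\ref{t.main}.}
By adjusting the constant, we may assume that $n$ is large. Take $N = n+1$ and $\lambda = c_n^{1/n} \in [\mu,2d]$. Theorem~\ref{t.kraft} gives $2N \sum_{m \geq N} p_m \lambda^{-m} \leq 1$. By~(\ref{e.closing}) and Proposition~\ref{p.spread},
$$
\psaw_n \big( \Gamma \closes \big) = \lambda \cdot 2N p_N \lambda^{-N} \leq 2d \, \bigg( C \Big( \frac{\log N}{N} \Big)^{1/2} + \frac{4}{N} \bigg) \, ,
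$$
which is a bound of the required form. \qed

\medskip

The proposition comes from a dichotomy. Polygons that are easy to shorten must be rare, or else Lemma~\ref{l.polygon} would fail at a smaller length. Nearly all the others are easy to lengthen, and they contribute to many later terms of the series.

\subsection{Lengthening and shortening a polygon}

A {\em plaquette} is a polygon of length four, that is, the boundary of a unit square.

\begin{definition}
Let $\omega$ be a polygon. A plaquette $f$ is a {\em vacancy} of $\omega$ if the two share exactly one edge and exactly two vertices. It is a {\em hairpin} of $\omega$ if they share exactly three edges. We write $a(\omega)$ for the number of vacancies and $b(\omega)$ for the number of hairpins.
\end{definition}

To {\em flip} $f$ is to replace $\omega$ by the symmetric difference $\omega \flip f$ of the edge sets. Flipping a vacancy $f$ replaces one edge by a detour of three. The result is a polygon, longer by two, of which $f$ is a hairpin. Conversely, flipping a hairpin $f$ gives a polygon, shorter by two, of which $f$ is a vacancy.

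Flips define a multigraph on $\bigcup_m \sap_m$. It has one {\em link} for each translation class of pairs $(\omega,f)$ with $f$ a vacancy of $\omega$, and this link joins the classes of $\omega$ and $\omega \flip f$. No polygon is fixed by a non-zero translation. Hence the class of $\omega$ has exactly $a(\omega)$ links to longer polygons and $b(\omega)$ links to shorter ones. From now on, we use the same symbol for a polygon and its class.

Whether a plaquette is a vacancy or a hairpin depends only on which of its vertices and edges belong to the polygon. Flipping $f$ can thus affect only the plaquettes that share a vertex with $f$. Each vertex lies in $2d(d-1)$ plaquettes, so, with $D = 8d^2$,
\begin{equation}\label{e.lipschitz}
\text{one flip changes each of $a$ and $b$ by at most $D$.}
\end{equation}

\begin{lemma}\label{l.flips}
Let $S \subseteq \sap_N$ and $r > 0$, and let $K \geq 1$ be an integer with $N - 2K \geq 4$.
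\begin{enumerate}
\item If $a - DK \geq r (b + DK)$ on $S$, then $p_{N+2k} \geq r^k |S|$ for $0 \leq k \leq K$.
\item If $b - DK \geq r (a + DK)$ on $S$, then $p_{N-2k} \geq r^k |S|$ for $0 \leq k \leq K$.
\end{enumerate}
\end{lemma}

\noindent{\bf Proof: (1).}
Let $S_k \subseteq \sap_{N+2k}$ consist of the polygons that can be reached from $S_0 = S$ by $k$ lengthening flips. Take $k < K$ and $\omega \in S_k$, and choose $\omega_0 \in S$ from which $\omega$ is so reached. By~(\ref{e.lipschitz}),
$$
a(\omega) \geq a(\omega_0) - DK \geq r \big( b(\omega_0) + DK \big) > 0 \, .
$$
If $\omega' \in S_{k+1}$ is linked to $\omega$, then $b(\omega') \leq b(\omega_0) + DK$, again by~(\ref{e.lipschitz}). Hence $a(\omega) \geq r \, b(\omega')$. Summing over all links $\omega \to \omega'$ from $S_k$ to $S_{k+1}$, we find that
$$
|S_k| = \sum_{\omega \to \omega'} \frac{1}{a(\omega)} \leq \frac1r \sum_{\omega \to \omega'} \frac{1}{b(\omega')} \leq \frac{|S_{k+1}|}{r} \, .
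$$
The claim follows by induction.

\noindent{\bf (2).} Use shortening flips, and exchange the roles of $a$ and $b$. \qed

\subsection{Polygons with few hairpins are rare}

The pattern theorem is needed only to ensure that the errors $DK$ in Lemma~\ref{l.flips} are small compared with $b$.

\begin{lemma}\label{l.hairpins}
There is a constant $\delta > 0$ such that, for all sufficiently large even $N$,
$$
\# \big\{ \omega \in \sap_N : b(\omega) < \delta N \big\} \leq N^{-2} \mu^N \, .
$$
\end{lemma}

\noindent{\bf Proof.}
Let $\chi$ be a walk with the three steps $e_2, e_1, -e_2$. Repeating the steps $e_2,e_1,-e_2,e_1$ produces walks with arbitrarily many occurrences of $\chi$. Let $\kappa$ be given by Theorem~\ref{t.kesten}, and set $\delta = \kappa/2$.

Assign to each $\omega \in \sap_N$ one of its closing walks in $\saw_{N-1}$. This assignment is injective. When $N > 4$, distinct occurrences of $\chi$ in the walk give distinct hairpins of $\omega$. If $b(\omega) < \delta N$, the walk thus has at most $\kappa (N-1)$ occurrences. By Theorem~\ref{t.kesten}, the number of such walks is exponentially smaller than $\mu^N$. \qed

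\subsection{Counting three classes of polygons}

We now make the dichotomy precise.

\medskip

\noindent{\bf Proof of Proposition~\ref{p.spread}.}
With $\delta$ as in Lemma~\ref{l.hairpins}, set
$$
K = \big\lceil (N \log N)^{1/2} \big\rceil \, , \qquad s = \frac{2 \log N}{K} \, , \qquad t = s + \frac{4DK}{\delta N} \, .
$$
Then $e^{-sK} = N^{-2}$, and $t$ is at most a constant multiple of $(N^{-1}\log N)^{1/2}$. Take $N$ large enough that Lemma~\ref{l.hairpins} applies, $N - 2K \geq 4$ and $t \leq 1/2$. Put $\rho = \lambda^2 e^{-s}$, and note that $\rho \geq 1$ because $\lambda \geq \mu \geq 2$. Partition $\sap_N$ into the sets
\begin{align*}
S^0 & = \big\{ b < \delta N \big\} \, , \\
S^- & = \big\{ b \geq \delta N \, , \ a + DK \leq \rho (b - DK) \big\} \, , \\
S^+ & = \big\{ b \geq \delta N \, , \ a + DK > \rho (b - DK) \big\} \, .
\end{align*}
By Lemma~\ref{l.hairpins},
\begin{equation}\label{e.szero}
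|S^0| \leq N^{-2} \lambda^N \, .
\end{equation}
For $S^-$, we apply Lemma~\ref{l.flips}(2) with $r = 1/\rho$ and then Lemma~\ref{l.polygon}:
\begin{equation}\label{e.sminus}
|S^-| \leq \rho^K p_{N-2K} \leq \lambda^{2K} e^{-sK} \lambda^{N-2K} = N^{-2} \lambda^N \, .
\end{equation}
On $S^+$, we have $a - DK > \rho(b - DK) - 2DK \geq \rho (b - 3DK)$, and so
$$
\frac{a - DK}{b + DK} \geq \rho \Big( 1 - \frac{4DK}{b + DK} \Big) \geq \lambda^2 (1-s) \Big( 1 - \frac{4DK}{\delta N} \Big) \geq \lambda^2 (1-t) \, .
$$
Lemma~\ref{l.flips}(1) now gives $p_{N+2k} \geq \lambda^{2k} (1-t)^k |S^+|$ for $0 \leq k \leq K$. Since $(1-t)^{K+1} \leq e^{-sK} \leq 1/2$, it follows that
\begin{equation}\label{e.splus}
\sum_{m \geq N} p_m \lambda^{-m} \geq |S^+| \, \lambda^{-N} \sum_{k=0}^K (1-t)^k \geq \frac{|S^+| \, \lambda^{-N}}{2t} \, .
\end{equation}
As $p_N = |S^0| + |S^-| + |S^+|$, the bounds (\ref{e.szero}), (\ref{e.sminus}) and~(\ref{e.splus}) combine to give
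$$
p_N \lambda^{-N} \leq 2t \sum_{m \geq N} p_m \lambda^{-m} + \frac{2}{N^2} \, .
$$
This proves the proposition, and with it Theorem~\ref{t.main}. \qed

\end{document}
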